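\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\pass}{\mathrm{pass}}
\newcommand{\lp}{\mathrm{loop}}

\begin{document}

\title{Doubled actions and the worst case of Howard's policy iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Howard's policy iteration solves a Markov decision process with $n$ states and $k$ actions per state in fewer than $k^n$ iterations, because it never repeats a policy. We show that this trivial bound is close to the truth: for all $n\ge3$ and $k\ge6$, the method can take $2\lfloor k/3\rfloor^{n-1}-2$ iterations. A second construction handles small $k$. Hence the worst case is $k^{\Theta(n)}$ for all $k\ge2$, and it is $k^{(1-o(1))n}$ when $n$ and $k$ both grow. The proof resembles a doubling construction from the study of abstract polyhedral graphs.
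\end{abstract}

\noindent{\small {\bf MSC:} 90C40, 90C05, 68Q25\\
{\bf Keywords:} Markov decision processes, policy iteration, lower bounds}

\section{Introduction}\label{sec:intro}

Howard's policy iteration~\cite{Howard} is a standard exact method for solving Markov decision processes. It evaluates the current policy, moves every state to the action that looks best under this evaluation, and repeats. Let $H(n,k)$ be the largest number of iterations it can take on a process with $n$ states and at most $k$ actions per state. The best upper bounds we know of~\cite{MS,HGDJ} improve on the trivial bound $k^n$ only by a factor of order $n$. Fearnley~\cite{Fearnley} proved a lower bound of $\Omega(2^{n/7})$, with $k$ proportional to $n$. These results leave the order of $\log H(n,k)$ open. They are consistent both with $H(n,k)=k^{\Theta(n)}$ and with $H(n,k)\le 2^{O(n)}k^{O(1)}$.

The question is also one about linear programming. Policies are the vertices of a polytope which is combinatorially a product of simplices, and Howard's method is a simplex method that makes many pivots at once. Long improving paths in such polytopes have been known since Klee and Minty~\cite{KM}. The difficulty is that simultaneous pivots skip over most of such a path. For background, see the book~\cite{Puterman}.

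A similar difficulty arises for diameters of polytopes, where a long path proves nothing if it has shortcuts. In his work on subset partition graphs, Kim~\cite{Kim} removes the shortcuts from a Hamiltonian path by doubling every symbol, in a construction that he credits to Santos. He also proposes a general plan: build a long example in a flexible abstraction, adjust it by simple operations, and then realize it.

In this paper, we give an argument of a similar shape for policy iteration. We define an abstraction called a \emph{score system}, and we show that all of its runs can be realized by Howard's method. Doubling actions then gives our main result (Theorem~\ref{thm:main}):
\[
H(n,k)\ \ge\ 2\lfloor k/3\rfloor^{\,n-1}-2\qquad(n\ge3,\ k\ge6).
\]
We also give an exponential lower bound with two actions per state (Theorem~\ref{thm:two}). Together these show that $H(n,k)=k^{\Theta(n)}$ for all $k\ge2$, and that the constant in the exponent tends to $1$ as $n$ and $k$ grow. The examples involve no ties and have numbers of polynomial bit length. They apply to the total, discounted and average reward criteria.

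\vskip12pt
\noindent{\bf Outline of the paper:} Section~\ref{sec:previous} fixes notation and reviews earlier bounds and constructions. Section~\ref{sec:score} introduces score systems, their realization, and two operations on processes. The bounds are proved in Section~\ref{sec:bounds}. Section~\ref{sec:final} describes what remains open.

\section{Previous bounds and constructions}\label{sec:previous}

\subsection{Markov decision processes and Howard's rule}

A \emph{process} has a set $S$ of $n$ states, and a terminal state which we do not count. Each $s\in S$ has its own finite non-empty set $E_s$ of \emph{actions}. An action $e$ has a reward $r_e\in\mathbb R$ and a non-negative row vector $p_e\in\mathbb R^S$ whose entries sum to at most $1$. Taking $e$ pays $r_e$, moves to the state $u$ with probability $p_e(u)$, and terminates with the remaining probability.

A \emph{policy} $\pi$ selects an action $\pi(s)\in E_s$ at every state. This gives a matrix $P_\pi$ and a reward vector $r_\pi$. Our processes are \emph{transient}, meaning that every policy terminates almost surely. The \emph{value vector} of $\pi$ is $v^\pi=(I-P_\pi)^{-1}r_\pi$, and the \emph{advantage} of $e\in E_s$ is
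\[
A^\pi(e)=r_e+p_ev^\pi-v^\pi_s .
\]
The current action $\pi(s)$ has advantage zero.

In one iteration of \emph{Howard's rule}, every state moves to an action of maximum advantage, keeping its current action if that is a maximizer. The method stops when nothing changes. We let $H(n,k)$ denote the maximum number of policy changes, over all transient processes with $n$ states and at most $k$ actions per state, and over all initial policies. It is non-decreasing in $n$ and $k$.

A sequence of policies $\pi_0,\dots,\pi_\ell$ is a \emph{strict run} of length $\ell$ if, for all $t<\ell$, we have $\pi_{t+1}\ne\pi_t$ and each $\pi_{t+1}(s)$ is the unique maximizer of $A^{\pi_t}$ on $E_s$. Howard's rule follows a strict run however it breaks ties.

\begin{remark}\label{rem:criteria}
Regard the terminal state as an ordinary absorbing state with reward zero, so that there are $n+1$ states. Discounting replaces each $p_e$ by $\gamma p_e$. All advantages are continuous at $\gamma=1$, so a strict run remains a strict run for all $\gamma<1$ close enough to $1$. Under the average reward criterion, every policy has gain zero and relative values $v^\pi$, so the run is again unchanged.
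\end{remark}

\subsection{Previous bounds}

Mansour and Singh~\cite{MS} proved an upper bound of $O(k^n/n)$ iterations, and Hollanders, Gerencs\'er, Delvenne and Jungers~\cite{HGDJ} improved the constant. For a fixed discount factor the number of iterations is polynomial~\cite{Ye,HMZ}, so hard examples need $\gamma$ very close to $1$.

Friedmann~\cite{Friedmann} proved an exponential lower bound for strategy iteration on parity games, including games of outdegree two. Fearnley~\cite{Fearnley} adapted the construction to Markov decision processes, and it was extended to discounted rewards in~\cite{HDJ}. These examples are binary counters with several states per bit. For abstract cubes, which need not come from any process, Schurr and Szab\'o~\cite{SS} obtained a lower bound of order $2^{n/2}$.

The dependence on $k$ was studied by Ashutosh et al.~\cite{Ashutosh}. They proved a lower bound of $\Omega(k^{n/2})$ for a switching rule designed for that purpose, which is not Howard's rule. We know of no earlier lower bound of the form $k^{\Omega(n)}$, uniform in $k$, for Howard's rule.

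We borrow three devices from this literature. Friedmann and Fearnley delay a large improvement by hiding it behind a cycle and offering a stream of small improvements instead. Disser and Mosis~\cite{DM} rescale advantages by small probabilities so that a greedy rule imitates a least-index rule. Separating the scales of successive coordinates goes back to~\cite{KM}.

\subsection{Doubling}

Theorem~4.4 of~\cite{Kim} starts from a Hamiltonian path $Z_1,\dots,Z_t$ in a simple polytope, where each vertex is written as a set of symbols. It passes to the sets $Z_i\cup Z_i'$, where $Z_i'$ is a copy of $Z_i$ on new symbols. No two doubled sets are adjacent, so the shortcuts disappear, and intermediate sets restore the intended steps. Doubling was developed further by H\"ahnle~\cite{Hahnle} and by Bogart and Kim~\cite{BK}.

Our construction resembles that of~\cite{Kim}. Our symbols are actions, and our long path is a counter in a base proportional to $k$, with one state per digit. We double in two places. First, every digit action is replaced by two copies. A state that ought to wait moves back and forth between the copies instead of taking a shortcut. Second, the fastest state is replaced by two copies that follow the same path together. Their difference is the oscillating signal that keeps all the waiting states busy.

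\section{Score systems}\label{sec:score}

Our abstraction drops the requirement that transition probabilities be non-negative. It also replaces the greedy choice by a fixed order of preference.

\begin{definition}
A \emph{score system} consists of a finite set $S$ of states, each with a \emph{level} $h(s)\in\mathbb Z_{\ge0}$ and an ordered non-empty list $E_s$ of actions. Each action $e\in E_s$ carries two affine functions of $y\in\mathbb R^S$:
\begin{itemize}
\item a {\bf score} $f_e$, which depends only on the coordinates $y_u$ with $h(u)>h(s)$;
\item a {\bf bonus} $g_e$, which may depend on all coordinates.
\end{itemize}
Two actions in $E_s$ are \emph{twins} if they have the same score function. The \emph{profile} $y^\pi$ of a policy $\pi$ is the solution of $y_s=f_{\pi(s)}(y)$ for all $s\in S$.
\end{definition}

The profile exists and is unique, since it can be computed from the top level downward. Bonuses do not affect it. They serve only to compare twins.

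\begin{definition}
Let $\pi$ be a policy, let $c=\pi(s)$, and let $e\in E_s\setminus\{c\}$. We call $e$ \emph{better} if $f_e(y^\pi)>f_c(y^\pi)$, or if $e$ and $c$ are twins and $g_e(y^\pi)>g_c(y^\pi)$. We define \emph{worse} by reversing both inequalities.

We write $\pi\to\pi'$ if $\pi'\neq\pi$ and every state $s$ satisfies one of the following:
\begin{enumerate}
\item $\pi'(s)$ is better, and all actions before it in the list, except $\pi(s)$, are worse;
\item $\pi'(s)=\pi(s)$, and all other actions in the list are worse.
\end{enumerate}
A sequence $\pi_0\to\dots\to\pi_\ell$ is a \emph{run} of length $\ell$.
\end{definition}

In short, all states move at the same time, each to its first better action.

\begin{example}
Give each of $n$ states the constant scores $1,\dots,k$, listed in this order. A run has length at most $k-1$, because all states advance together. Now let two twins be consecutive in such a list. As long as the unused twin has the larger bonus at every step, the state alternates between the two and does not advance.
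\end{example}

\begin{lemma}[Realization]\label{lem:realize}
For every score system there is a process with the same states and actions in which, under every policy, better actions have positive advantage and worse actions have negative advantage. Every action of this process terminates with probability at least $\frac14$.
\end{lemma}

\begin{proof}
Let $n=|S|$. Choose an integer $W\ge1$ that bounds, for every score, the sum of the absolute values of its linear coefficients. Put $\lambda=8nW$ and $d_s=\lambda^{h(s)}$. For $v\in\mathbb R^S$ define
\[
\bar v=\frac1{2n}\sum_{u\in S}v_u,\qquad (Lv)_s=\frac{v_s-\bar v}{d_s}.
\]
Let $\kappa>0$ be a parameter. For $e\in E_s$, define $r_e$ and $p_e$ by the following identity between affine functions of $v$:
\[
r_e+p_ev=\bar v+d_s\,(f_e+\kappa g_e)(Lv).
\]

The coefficients of $(Lv)_u$ are at most $1/d_u$ in absolute value, and $f_e$ involves only states $u$ with $d_u\ge\lambda d_s$. So the linear coefficients of $d_sf_e(Lv)$ are at most $W/\lambda=1/(8n)$ in absolute value. For small $\kappa$, the same bound holds for $\kappa d_sg_e(Lv)$. All entries of $p_e$ then lie in $[\frac1{4n},\frac3{4n}]$. Thus we have a transient process with the stated termination probability.

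Fix a policy $\pi$ and put $z=Lv^\pi$. Since $v_s^\pi=\bar v^\pi+d_sz_s$, every $e\in E_s$ satisfies
\[
A^\pi(e)=d_s\bigl((f_e+\kappa g_e)(z)-z_s\bigr).
\]
Current actions have advantage zero, so $z_s=(f_{\pi(s)}+\kappa g_{\pi(s)})(z)$ for all $s$. At $\kappa=0$, this linear system is triangular with unit diagonal, and its solution is $y^\pi$. Hence $z\to y^\pi$ as $\kappa\to0$. Writing $c=\pi(s)$, we have
\[
A^\pi(e)=d_s\bigl((f_e-f_c)(z)+\kappa\,(g_e-g_c)(z)\bigr).
\]
If $(f_e-f_c)(y^\pi)\ne0$, then the first term determines the sign for small $\kappa$. If $e$ and $c$ are twins, then the first term vanishes identically. For small $\kappa$ the second term then has the sign of $(g_e-g_c)(y^\pi)$, whenever this number is non-zero. There are finitely many policies and actions, so one choice of $\kappa$ serves for all of them.
\end{proof}

We use two operations on the process of Lemma~\ref{lem:realize}. Both depend on a parameter $\eta\in(0,1)$.
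\begin{enumerate}
\item {\bf Delay:} For every state $s$, replace the $i$-th action $e$ in its list by the action with reward $\eta^ir_e$ and transition vector $\eta^ip_e+(1-\eta^i)\mathbf 1_s$. Here $\mathbf 1_s$ is the unit row vector at $s$.
\item {\bf Splitting:} Let $s$ have three actions $D^-,D^+,R$. Add a new state $s'$. The state $s$ keeps $D^-$ and gains the action $\pass$, which moves to $s'$ with reward zero. The state $s'$ has $D^+$ and the action $\lp$, with reward $\eta r_R$ and transition vector $\eta p_R+(1-\eta)\mathbf 1_s$. No action other than $\pass$ leads to $s'$.
\end{enumerate}
After either operation, the process terminates within two steps with positive probability from every state, so it is still transient.

\begin{lemma}\label{lem:delay}
For small $\eta$, every run of the score system is a strict run of the delayed process.
\end{lemma}

\begin{proof}
Delay multiplies $I-P_\pi$ and $r_\pi$ on the left by the same positive diagonal matrix. So it preserves all value vectors, and it multiplies the advantage of the $i$-th action by $\eta^i$. Choose $\eta$ smaller than the ratio of any two positive advantages in the undelayed process, over all policies. If a state has an action of positive advantage, then the first such action is now the unique maximizer. If all its other actions have negative advantage, then its current action is the unique maximizer. By Lemma~\ref{lem:realize}, these are the two cases in the definition of $\pi\to\pi'$.
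\end{proof}

At a split state, a policy selects a pair of actions, one at $s$ and one at $s'$. We say that $(D^-,D^+)$ and $(D^-,\lp)$ \emph{represent} $D^-$, that $(\pass,D^+)$ represents $D^+$, and that $(\pass,\lp)$ represents $R$.

\begin{lemma}\label{lem:split}
Split any set of three-action states, with $\eta$ small. Let $\tilde\pi$ be a policy of the new process that represents the policy $\pi$ of the old one. At unsplit states, the advantages under $\tilde\pi$ and $\pi$ agree. At a split state, let $\alpha^-,\alpha^+,\alpha^R$ be the advantages of $D^-,D^+,R$ under $\pi$. In each of the following cases, the last column gives the unique maximizers at $s$ and $s'$.
\[
\begin{array}{c|l|l|l}
 &\text{current pair}&\text{signs}&\text{next pair}\\ \hline
\mathrm{(a)}&(\pass,\lp)&\alpha^-,\alpha^+<0&(\pass,\lp)\\
\mathrm{(b)}&(\pass,\lp)&\alpha^-,\alpha^+>0&(D^-,D^+)\\
\mathrm{(c)}&(\pass,D^+)&\alpha^-,\alpha^R>0&(D^-,\lp)\\
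\mathrm{(d)}&(D^-,D^+)\text{ or }(D^-,\lp)&\alpha^+,\alpha^R>0&(\pass,D^+)\\
\mathrm{(e)}&(D^-,\lp)&\alpha^+<0<\alpha^R&(\pass,\lp)
\end{array}
\]
\end{lemma}

\begin{proof}
Extend $v^\pi$ to each new state by $v_{s'}=v^\pi_s+\theta$, where $\theta=\alpha^+$ if $s'$ uses $D^+$, and $\theta=\eta\alpha^R$ if $s'$ uses $\lp$. Computed with this vector, the advantages of $D^-$, $\pass$, $D^+$ and $\lp$ are
\[
\alpha^-,\qquad\theta,\qquad\alpha^+-\theta,\qquad\eta\alpha^R-\theta .
\]
The advantages at unsplit states are unchanged. The represented action has advantage zero under $\pi$, so these numbers vanish for all actions used by $\tilde\pi$. Hence the extended vector is $v^{\tilde\pi}$.

It follows that $s$ compares $\alpha^-$ with $\theta$, while $s'$ compares $\alpha^+$ with $\eta\alpha^R$. In (a) and (b) we have $\theta=\alpha^R=0$. In (c) we have $\theta=\alpha^+=0$. In (d) and (e) we have $\alpha^-=0<\theta$. This gives the table, provided that $\eta\alpha^R<\alpha^+$ in case (d), which holds for small $\eta$.
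\end{proof}

\begin{remark}\label{rem:bits}
In the systems below, the levels are at most $2n$, and all coefficients are half-integers bounded by a polynomial in $n$ and $k$. The parameters $\kappa$, $\eta$ and $1-\gamma$ are chosen in this order. Each must be so small that finitely many rational functions of it have the signs they have just to the right of zero. By Cramer's rule, these functions are quotients of integer polynomials whose coefficients have polynomial bit length. A non-zero integer polynomial with coefficients bounded by $C$ has no root in $(0,\frac1{C+1})$. So all numbers in our processes can be taken to be rationals of bit length polynomial in $n$ and $k$.
\end{remark}

\section{Upper and lower bounds}\label{sec:bounds}

\subsection{Upper bound}

We recall the standard argument for the trivial bound. Suppose that Howard's rule changes $\pi$ to $\pi'$, and put $a_s=A^\pi(\pi'(s))$. Then $a\ge0$, $a\ne0$, and
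\[
v^{\pi'}-v^\pi=(I-P_{\pi'})^{-1}a=\sum_{t\ge0}P_{\pi'}^t\,a\ \ge\ a .
\]
Thus no policy occurs twice, and $H(n,k)<k^n$.

\subsection{Lower bounds}

We first prove the general lower bound. Then we treat the subclass of processes with two actions per state.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $k\ge6$ and $K=\lfloor k/3\rfloor$. There is a transient process with $n$ states and at most $k$ actions per state that has a strict run of length $2K^{n-1}-2$. In particular,
\[
H(n,k)\ge 2\lfloor k/3\rfloor^{\,n-1}-2 .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:delay}, it suffices to construct a score system with a run of this length. Put $m=n-2$. The states are $0,0',1,\dots,m$. The states $0$ and $0'$ have level $0$, and the state $j\ge1$ has level $j$. There are three kinds of actions, and bonuses are zero unless specified.

\begin{itemize}
\item {\bf Tick actions.} The states $0$ and $0'$ have actions $T_1,\dots,T_{2K-1}$. At $0$, the score of $T_a$ is $a$. At $0'$, it is $a+\frac12$ for odd $a$ and $a$ for even $a$. At both states, these scores increase strictly with $a$ and lie in $[1,2K)$.

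\item {\bf Digit actions.} Each state $j\ge1$ has twins $D_a^-,D_a^+$ of score $a$, for $a=1,\dots,K$. The bonus of $D_a^+$ is
\[
g_j=\beta_j-\tfrac12-Kn\,(1-\omega),
\]
where
\[
\omega=2(y_{0'}-y_0),\qquad \beta_j=(2K-1-y_0)+\sum_{l=1}^{j-1}(K-y_l).
\]

\item {\bf Carry actions.} Each state of level $j<m$ has actions $C_1,\dots,C_K$, with scores
\[
f_{C_b}=2K(b+1-y_{j+1})\quad(b<K),\qquad f_{C_K}=2y_{j+1}.
\]
\end{itemize}
The lists are
\begin{align*}
&T_1,\ T_2,\ \dots,\ T_{2K-1},\ C_1,\dots,C_K&&\text{at $0$ and $0'$},\\
&D_1^-,D_1^+,\ D_2^+,D_2^-,\ \dots,\ D_K^+,D_K^-,\ C_1,\dots,C_K&&\text{at $j\ge1$},
\end{align*}
with the carry actions omitted at the state $m$. Note that $D_a^+$ precedes $D_a^-$ except when $a=1$. Every list has at most $3K\le k$ entries.

We record three facts.
\begin{enumerate}
\item[(i)] If $\omega=1$, then $g_j=\beta_j-\frac12$. If $\omega=0$ and $y\ge0$, then $g_j<0$, because $\beta_j<Kn$.
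\item[(ii)] If a state uses a digit action whose twin is better, then it moves to that twin. Indeed, all earlier actions outside this pair have smaller score.
\item[(iii)] If $y_{j+1}=b\in\{1,\dots,K\}$, then at level $j$ the action $C_b$ has score $2K$, while $C_1,\dots,C_{b-1}$ have scores at most $0$.
\end{enumerate}

We now define the policies of the run. For $x\in\{1,\dots,K\}^m$ and $1\le a\le2K-1$, let $\pi(x,a)$ use $T_a$ at $0$ and $0'$. At each $j\ge1$, let it use $D^-_{x_j}$ if $a$ is odd and $D^+_{x_j}$ if $a$ is even. Its profile has $y_0=a$ and $y_j=x_j$, with $\omega=1$ for odd $a$ and $\omega=0$ for even $a$.

For $x\ne(K,\dots,K)$, let $i$ be the least index with $x_i<K$, and let
\[
x^+=(1,\dots,1,\ x_i+1,\ x_{i+1},\dots,x_m)
\]
be the next value of the counter. Let $\pi^*(x)$ use $C_{x_{j+1}}$ at every state of level $j<i$, and $D^+_{x^+_j}$ at every state $j\ge i$. Its profile has $y_j=x_j^+$ for $j\ge i$. At level $i-1$, the action is $C_{x_i}$ with $x_i<K$, and its score is $0$ because $y_i=x_i+1$. Every lower level uses $C_K$, whose score is $0$ by downward induction. So all coordinates below level $i$ vanish, and $\omega=0$.

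We verify three kinds of steps.

\medskip
\noindent\emph{Step 1: $\pi(x,a)\to\pi(x,a+1)$ for $a<2K-1$.}
At $0$ and $0'$, the actions before $T_a$ are worse and $T_{a+1}$ is better. Consider a state $j\ge1$. If $a$ is odd, then $\omega=1$ and $\beta_j\ge1$, so $g_j>0$. If $a$ is even, then $g_j<0$ by~(i). In both cases the unused twin is better, and (ii) applies.

\medskip
\noindent\emph{Step 2: $\pi(x,2K-1)\to\pi^*(x)$ for $x\ne(K,\dots,K)$.}
Here $\omega=1$, and every state $j\ge1$ uses $D^-_{x_j}$. Moreover, $\beta_j=\sum_{l=1}^{j-1}(K-x_l)$ is zero for $j\le i$ and at least $1$ for $j>i$.
\begin{itemize}
\item If $j>i$, then $g_j>0$, so the state $j$ moves to $D^+_{x_j}$ by~(ii).
\item At the state $i$ we have $g_i=-\frac12$. So the twin is worse, as are all smaller digits. The next action in the list after this pair is $D^+_{x_i+1}$, and it is better.
\item A state of level $j<i$ uses $T_{2K-1}$ or $D_K^-$, so its current score lies in $[1,2K)$. All its other tick or digit actions are worse, since $g_j=-\frac12$ when $j\ge1$. By~(iii), the carry actions before $C_{x_{j+1}}$ are worse and $C_{x_{j+1}}$ is better.
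\end{itemize}

\noindent\emph{Step 3: $\pi^*(x)\to\pi(x^+,1)$.}
A state of level less than $i$ has current score $0$. The first action in its list is $T_1$ or $D_1^-$, which has positive score and is therefore better. A state $j\ge i$ uses $D^+_{x_j^+}$, and $g_j<0$ by~(i). By~(ii) it moves to $D^-_{x_j^+}$.

\medskip
Starting from $\pi((1,\dots,1),1)$, these steps pass through all $K^m$ values of the counter. Step~1 occurs $(2K-2)K^m$ times, and Steps~2 and~3 occur $K^m-1$ times each. The total is $2K^{m+1}-2=2K^{n-1}-2$.
\end{proof}

\begin{example}
For $n=3$ and $K=2$, the states $0$ and $0'$ both use the first action in each pair below, and the state $1$ uses the second:
\begin{align*}
(T_1,D_1^-)&\to(T_2,D_1^+)\to(T_3,D_1^-)\to(C_1,D_2^+)\\
&\to(T_1,D_2^-)\to(T_2,D_2^+)\to(T_3,D_2^-).
\end{align*}
The state $1$ has an action of larger score from the start, but its twins hold it back for two steps.
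\end{example}

Delay has no effect on Howard's rule at a state with only two actions, so for small $k$ we use splitting instead. The resulting gadget is in the spirit of Friedmann's games of outdegree two, and we claim no priority for exponential growth in this case. The explicit bound is included to make Corollary~\ref{cor:order} self-contained.

\begin{theorem}\label{thm:two}
For every $m\ge1$, there is a transient process with $3m-1$ states and two actions per state that has a strict run of length $2^{m+1}-2$. In particular, for $n\ge2$,
\[
H(n,2)\ge 2^{\lfloor (n+1)/3\rfloor+1}-2 .
\]
\end{theorem}

\begin{proof}
We define a score system with states $s_1,\dots,s_m$ and $t_0,\dots,t_{m-1}$. The state $s_j$ has level $2j$ and coordinate $y_j$. The state $t_j$ has level $2j+1$ and coordinate $w_j$. Let $w_m$ denote the constant $1$.
\begin{itemize}
\item The state $t_j$ has two actions $\sigma=\pm1$, with scores $\sigma\,(w_{j+1}-2y_{j+1})$.
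\item The state $s_j$ has the list $D^-,D^+,R$, with scores $0,0,w_j$. We omit $D^+$ at $s_1$. The only non-zero bonus is that of $D^+$, namely
\[
g_j=\sum_{l=1}^{j-1}(1-y_l)-\tfrac12-m(1-w_0).
\]
\end{itemize}

For $x\in\{0,1\}^m$, let $\pi(x)$ use $\sigma=1-2x_{j+1}$ at $t_j$. At $s_j$, let it use $R$ if $x_j=1$ and $D^-$ if $x_j=0$. By downward induction, its profile has $w_j=1$ and $y_j=x_j$ for all $j$.

For $x\ne(1,\dots,1)$, let $i$ be the least index with $x_i=0$, and put $x^+=(0,\dots,0,1,x_{i+1},\dots,x_m)$. Obtain $\pi^*(x)$ from $\pi(x)$ by changing $D^-$ to $R$ at $s_i$, and $D^-$ to $D^+$ at every $s_j$ with $j>i$ and $x_j=0$.

The profile of $\pi^*(x)$ has $w_j=1$ and $y_j=x_j^+$ for $j\ge i$. The state $t_{i-1}$ uses $\sigma=1$, so $w_{i-1}=1-2=-1$. Suppose that $1\le j<i$ and $w_j=-1$. Then $y_j=-1$, because $s_j$ uses $R$. Also $w_{j-1}=-(-1+2)=-1$, because $t_{j-1}$ uses $\sigma=-1$. So all coordinates with index less than $i$ equal $-1$.

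We now classify all unused actions. The letters refer to the cases of Lemma~\ref{lem:split}, and statements about $D^+$ are ignored at $s_1$.

\medskip
\noindent\emph{Under $\pi(x)$.}
At every $t_j$ the other action is worse. At a state using $R$, both $D^-$ and $D^+$ are worse, which is case~(a). At a state $s_j$ using $D^-$, the action $R$ is better. Here $g_j=\sum_{l<j}(1-x_l)-\frac12$. So $D^+$ is better if $j>i$, which is case~(d), and worse if $j=i$, which is case~(e). Hence $\pi(x)\to\pi^*(x)$.

\medskip
\noindent\emph{Under $\pi^*(x)$.}
At $t_j$ the other action is better if $j<i$ and worse if $j\ge i$. The signs thus become $1-2x^+_{j+1}$ for all $j$. At $s_j$ with $j<i$, both $D^-$ and $D^+$ are better, which is case~(b). At a state $s_j$ using $R$ with $j\ge i$, both are worse, which is case~(a). At a state $s_j$ using $D^+$, we have $w_j=1$ and $g_j\le2(j-1)-\frac12-2m<0$. So $D^-$ and $R$ are better, which is case~(c). Hence $\pi^*(x)\to\pi(x^+)$.

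\medskip
This gives a run of length $2(2^m-1)$ from $\pi(0,\dots,0)$. Realize the system by Lemma~\ref{lem:realize}, and split $s_2,\dots,s_m$. The result has $3m-1$ states, each with two actions. Start every split state at the pair $(D^-,\lp)$.

We show by induction that Howard's rule makes strict choices that represent the run above. At an unsplit state, the sign of the advantage of the one unused action decides the choice. At a split state, Lemma~\ref{lem:split} gives the required pair, provided that in case~(e) the current pair is $(D^-,\lp)$. Case~(e) occurs at $s_j$ with $j\ge2$ only under a policy $\pi(x)$ with $x_1=1$ and $x_j=0$. The previous policy was then $\pi^*(x')$, where $x'_1=0$ and $x'_j=0$. So $s_j$ was in case~(c), and its pair is indeed $(D^-,\lp)$.
\end{proof}

Combining the two theorems with the upper bound determines the order of $\log H(n,k)$.

\begin{corollary}\label{cor:order}
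For all $n\ge3$ and $k\ge2$, we have $k^{n/14}\le H(n,k)<k^n$. Moreover,
\[
\frac{\log H(n,k)}{n\log k}\longrightarrow1\qquad\text{as }\min(n,k)\to\infty .
\]
\end{corollary}

\begin{proof}
For $k\ge6$ we have $\lfloor k/3\rfloor\ge k^{1/3}$, so Theorem~\ref{thm:main} gives
\[
H(n,k)\ge\lfloor k/3\rfloor^{n-1}\ge k^{2n/9}.
\]
The first of these inequalities also gives the limit. For $2\le k\le5$, Theorem~\ref{thm:two} gives $H(n,k)\ge2^{(n-1)/3}\ge2^{2n/9}\ge k^{2n/27}\ge k^{n/14}$.
\end{proof}

By Remark~\ref{rem:criteria}, both lower bounds hold for discounted and average rewards with one additional state.

\section{Final remarks and open problems}\label{sec:final}

Theorem~\ref{thm:main} rules out every bound of the form $F(n)\,k^{o(n)}$ for Howard's rule, and it shows that $H(n,n)=n^{(1-o(1))n}$. It does not determine the base of the exponential for fixed $k$. Our counter spends three actions on each value of a digit: two for the twins and one for the carry.

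\begin{problem}
Determine $\limsup_{n\to\infty}H(n,k)^{1/n}$. It lies between $\lfloor k/3\rfloor$ and $k$, and for $k=2$ it lies between $2^{1/3}$ and $2$.
\end{problem}

For a fixed number of states, the gap that remains is the cost of the copy $0'$, which stores no digit of its own.

\begin{problem}
For fixed $n\ge3$, find the order of growth of $H(n,k)$ in $k$. It is $\Omega(k^{n-1})$ and $O(k^n)$.
\end{problem}

Finally, the realization lemma and both operations depend on random transitions.

\begin{question}
Does a lower bound of $k^{(1-o(1))n}$ hold for deterministic processes?
\end{question}

\begin{thebibliography}{99}
\small

\bibitem{Ashutosh} K.~Ashutosh, S.~Consul, B.~Dedhia, P.~Khirwadkar, S.~Shah, and S.~Kalyanakrishnan. Lower bounds for policy iteration on multi-action MDPs. In \emph{Proc.\ IEEE CDC}, 2020.

\bibitem{BK} T.~C.~Bogart and E.~D.~Kim. Superlinear subset partition graphs with dimension reduction, strong adjacency, and endpoint count. \emph{Combinatorica} 38, 2018. arXiv:1409.7133.

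\bibitem{DM} Y.~Disser and N.~Mosis. A unified worst case for classical simplex and policy iteration pivot rules. In \emph{Proc.\ ISAAC}, 2023.

\bibitem{Fearnley} J.~Fearnley. Exponential lower bounds for policy iteration. In \emph{Proc.\ ICALP}, 2010.

\bibitem{Friedmann} O.~Friedmann. An exponential lower bound for the latest deterministic strategy iteration algorithms. \emph{Log.\ Methods Comput.\ Sci.} 7(3), 2011.

\bibitem{Hahnle} N.~H\"ahnle. Constructing subset partition graphs with strong adjacency and end-point count properties. Preprint, 2012.

\bibitem{HMZ} T.~D.~Hansen, P.~B.~Miltersen, and U.~Zwick. Strategy iteration is strongly polynomial for 2-player turn-based stochastic games with a constant discount factor. \emph{J.~ACM} 60, 2013.

\bibitem{HDJ} R.~Hollanders, J.-C.~Delvenne, and R.~M.~Jungers. The complexity of policy iteration is exponential for discounted Markov decision processes. In \emph{Proc.\ IEEE CDC}, 2012.

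\bibitem{HGDJ} R.~Hollanders, B.~Gerencs\'er, J.-C.~Delvenne, and R.~M.~Jungers. Improved bound on the worst case complexity of policy iteration. \emph{Oper.\ Res.\ Lett.} 44, 2016.

\bibitem{Howard} R.~A.~Howard. \emph{Dynamic Programming and Markov Processes}. MIT Press, 1960.

\bibitem{Kim} E.~D.~Kim. Polyhedral graph abstractions and an approach to the Linear Hirsch Conjecture. \emph{Math.\ Program.} 143, 2014.

\bibitem{KM} V.~Klee and G.~J.~Minty. How good is the simplex algorithm? In \emph{Inequalities III}. Academic Press, 1972.

\bibitem{MS} Y.~Mansour and S.~Singh. On the complexity of policy iteration. In \emph{Proc.\ UAI}, 1999.

\bibitem{Puterman} M.~L.~Puterman. \emph{Markov Decision Processes}. Wiley, 1994.

\bibitem{SS} I.~Schurr and T.~Szab\'o. Jumping doesn't help in abstract cubes. In \emph{Proc.\ IPCO}, 2005.

\bibitem{Ye} Y.~Ye. The simplex and policy-iteration methods are strongly polynomial for the Markov decision problem with a fixed discount rate. \emph{Math.\ Oper.\ Res.} 36, 2011.

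\end{thebibliography}

\end{document}
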